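\documentclass[a4paper,12pt]{article}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=2.6cm]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{hypinner}{Hypothesis}
\newenvironment{hyp}[1]{\renewcommand\thehypinner{#1}\hypinner}{\endhypinner}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\im}{{\rm i}}
\newcommand{\e}{\epsilon}
\newcommand{\jp}[1]{\langle #1\rangle}
\newcommand{\cA}{\mathcal A}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cP}{\mathcal P}
\newcommand{\cT}{\mathcal T}
\newcommand{\cV}{\mathcal V}
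\newcommand{\cZ}{\mathcal Z}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Op}{Op}

\begin{document}
\title{Almost global Sobolev stability for Hamiltonian PDEs on compact manifolds with dispersion of arbitrary order}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that small solutions of a class of semilinear Hamiltonian PDEs on compact manifolds keep their size $\e$, in the Sobolev norm of the datum, for times $\e^{-r}$ with $r$ arbitrary. Bambusi, Feola, Langella and Monzani obtained this for integrable linear parts of order $\beta>1$ with Bourgain clusters. Our theorem covers every order $\beta>0$. For $\beta<1$ it needs no integrability: it applies on every compact manifold, for almost every spectral multiplier. For $\beta\ge1$ the same holds whenever the Laplacian is integrable and steep. We also treat the Klein--Gordon equation, for instance on ellipsoids of revolution. Finally we disprove the extension to all manifolds for $\beta=2$: on a six dimensional nilmanifold, a nonlinear Schr\"odinger equation is unstable in polynomial time for every small and rapidly decaying multiplier.
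\end{abstract}
\tableofcontents

\section{Introduction}

Consider a Hamiltonian PDE on a compact manifold, with an elliptic equilibrium at the origin, and a datum of size $\e\ll1$ in $H^s$. We ask whether, for each $r$ and for $s$ large, the solution exists up to time $\e^{-r}$ and remains $O(\e)$ \emph{in the same space $H^s$}. We call this property almost global stability.

It was established in dimension one in \cite{Bam,BG}, on Zoll manifolds in \cite{BDGS}, and on flat tori, for linear parts of order $\beta>1$, in \cite{BFM}. Bambusi, Feola, Langella and Monzani \cite{BFLM} extended the last result to the globally integrable quantum systems of \cite{BL}. Their theorem requires $\beta>1$ and a partition of the modes into Bourgain clusters, and they leave the wave equation as an open problem.

On arbitrary compact manifolds, Bambusi, Bernier, Gr\'ebert and Imekraz \cite{BBGI}, following \cite{BFG}, proved almost global existence; see \cite{SLD} for manifolds with boundary. These results control only a norm much weaker than the one in which the datum is assumed bounded, and \cite{BBGI} leaves open whether the latter stays bounded. The case $\beta<1$ has been studied for translation invariant equations on tori, see \cite{YL} and the references there.

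In this paper we extend the theorem of \cite{BFLM} to the whole range $\beta>0$ (Theorem \ref{main}). Take as a model the linear part $(m-\Delta)^{\beta/2}+V$, with $V$ a spectral multiplier. Then we obtain the following.
\begin{itemize}
\item If $\beta<1$, stability holds on \emph{every} compact manifold, for almost every $V$.
\item If $\beta\ge1$, it holds for almost every $V$ whenever the Laplacian is integrable and steep. The new value is $\beta=1$, where Bourgain clusters do not exist. We also treat the Klein--Gordon equation, with the mass as the only parameter, on a class of manifolds which includes all ellipsoids of revolution.
\item If $\beta=2$, stability does \emph{not} hold on every compact manifold. It fails for some nonresonant $V$ on a manifold of dimension three, and for all small, rapidly decaying $V$ on a manifold of dimension six.
\end{itemize}

\noindent{\bf Scheme of the proof.} As in \cite{BFG,BFM,BFLM}, low and high modes are treated separately. For the low ones a finite dimensional Birkhoff normal form is enough. The high ones solve, up to a small error, a linear equation. We show that its coefficients have time frequencies close to integer combinations of the low linear frequencies. A Lyapunov--Schmidt reduction in time then leaves only the interactions between modes whose frequencies differ by such a combination. This gives clusters much finer than Bourgain's. Clusters in space and time come from the study of quasiperiodic problems \cite{Bou,BB}.

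For $\beta\ge1$ we prove that these clusters are dyadic by combining steepness with Yomdin's quantitative Sard theorem, which was brought into Nekhoroshev theory by Niederman \cite{Nie}. For $\beta<1$ they are not dyadic. In this case the differences of neighbouring high frequencies are much smaller than the small divisors, a fact also used in \cite{YL} (see \cite{Mon} for linear equations). We deduce that the reduced equation commutes with time translations, and we use a power of $\im\partial_t$ as Sobolev weight.

The counterexamples use resonant transport along equally spaced eigenvalues, which is known for linear time dependent equations \cite{Del,Mas}. Here the eigenvalues are Landau levels of a nilmanifold and the forcing is a periodic orbit of the nonlinear equation. In dimension six the spacings form a dense set, so the resonance can be reached by adjusting the amplitude of the orbit.

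Some questions remain open. We do not treat nonlinearities which lose derivatives. For the Klein--Gordon equation we leave out the surfaces of revolution whose action curve is algebraic and not straight. The nonlinearities in the counterexamples are polynomials of the type allowed in \cite{BFLM}, but they depend on the $L^2$ norm and are not gauge invariant.

\section{Statement of the Abstract Theorem}

Let $M$ be a compact connected Riemannian manifold of dimension $n$ without boundary. We normalize its measure $dx$ to have mass one, and study
\begin{equation}\label{eq}
\im\dot u=H_Lu+\nabla_{\bar u}P(u).
\end{equation}

\subsection{Assumptions on the linear system}

We suppose that $H_Le_j=\omega_je_j$, where $\omega_j\in\R$ and $(e_j)_{j\ge0}$ is an orthonormal basis of $L^2(M;\C)$. Each $e_j$ carries a \emph{label} $a_j\in\Z^d$, and $\Pi_a$ is the orthogonal projector on the span of the $e_j$ with label $a$. We put $\jp a=1+|a|$. The projectors on the labels with $\jp a\le K$ and $\jp a>K$ are $\Pi^{\le K}$ and $\Pi^{>K}$. We write $A\sim B$ for $A\lesssim B\lesssim A$.

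\begin{hyp}{H.0}[Labels]\label{H0}
(i) For every $s\ge0$, $\|u\|_s^2:=\sum_a\jp a^{2s}\|\Pi_au\|_{L^2}^2$ defines a norm equivalent to that of $H^s(M)$.
(ii) Complex conjugation permutes the ranges of the $\Pi_a$.
(iii) There is $\nu\ge0$ such that, for every integer $p\ge0$, multiplication by a function $f$ satisfies
\[
\|\Pi_af\Pi_b\|_{L^2\to L^2}\lesssim_p\jp{a-b}^{-p}\|f\|_{p+\nu}.
\]
\end{hyp}

By (i) and Weyl's law, $\#\{j:\jp{a_j}\le K\}\lesssim K^n$.

\begin{hyp}{H.1}[Growth]\label{H1}
There is $\beta>0$ such that $\omega_j\sim|a_j|^\beta$ for large $j$.
\end{hyp}

Let $\cL_{q,K}$ be the set of integer sequences $\ell$ with $\sum|\ell_j|\le q$ which are supported in $\{j:\jp{a_j}\le K\}$. Put
\[
\cF_{q,K}:=\{\ell\cdot\omega:\ \ell\in\cL_{q,K}\}.
\]

\begin{hyp}{H.2}[Non-resonance]\label{H2}
The indexes $j$ are partitioned into finite sets, called \emph{bands}, with $\jp{a_j}\sim\jp{a_k}$ uniformly for $j,k$ in the same band. Call $\ell$ \emph{resonant} if $\sum_{j\in B}\ell_j=0$ for every band $B$. For every $q$ there is $\tau$ such that, for large $K$, every nonresonant $\ell\in\cL_{q,K}$ satisfies $|\ell\cdot\omega|\ge K^{-\tau}$.
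\end{hyp}

\begin{definition}
A \emph{$(q,K,D)$-chain} is a finite sequence of indexes with $|a_j|\ge K^D$, in which any two consecutive terms $j,k$ satisfy
\[
|a_j-a_k|\le K,\qquad \dist(\omega_j-\omega_k,\cF_{q,K})\le K^{-D}.
\]
\end{definition}

We assume one of the next two conditions.

\begin{hyp}{H.3}[Dyadic chains]\label{H3}
There is $C_0$ such that for every $q$ there is $D\ge2$ with the following property. For large $K$, any two terms $j,k$ of a $(q,K,D)$-chain satisfy $\jp{a_j}\le C_0\jp{a_k}$.
\end{hyp}

\begin{hyp}{H.4}[Sublinear dispersion]\label{H4}
Every band has one element, and there is $\theta\in(0,1]$ such that
\begin{equation}\label{lip}
|\omega_j-\omega_k|\lesssim\jp{a_j-a_k}\jp{a_j}^{-\theta}\quad\text{whenever }|a_k|\ge|a_j|.
\end{equation}
\end{hyp}

\subsection{Assumption on the nonlinearity and statement}

\begin{hyp}{P}\label{HP}
One has $P(u)=P_0(\mathsf Su)$, where $\mathsf S$ is bounded, selfadjoint and diagonal in the basis $(e_j)$, and
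\[
P_0(v)=\int_MF(N(v),v(x),x)\,dx,\qquad N(v)=\int_M|v|^2dx .
\]
The function $F$ is real and smooth near $\{0\}\times\{0\}\times M$ in $\R\times\C\times M$, and $P_0$ vanishes to order at least three at the origin.
\end{hyp}

\begin{theorem}\label{main}
Assume \ref{H0}, \ref{H1}, \ref{H2}, \ref{HP}, and either \ref{H3} or \ref{H4}. For every integer $r\ge1$ there is $s_r$ such that for every $s\ge s_r$ there are $\e_0,C>0$ with the following property. If $\e:=\|u_0\|_s<\e_0$, then \eqref{eq} has a unique solution $u\in C([-\e^{-r},\e^{-r}];H^s)$ with $u(0)=u_0$, and
\[
\|u(t)\|_s\le C\e\qquad\text{for }|t|\le\e^{-r}.
\]
\end{theorem}

\subsection{Remarks on the abstract theorem}

Theorem \ref{main} contains the main theorem of \cite{BFLM}, whose linear hypotheses are called L.0--L.3 and where $\mathsf S=1$. There the labels are the joint eigenvalues of the quantum actions, up to a translation. Property \ref{H0}(iii) follows from the commutator estimates of \cite[Appendix B]{BFLM}, and \ref{H0}(ii) is used tacitly in \cite[Section 4.1]{BFLM}. Hypotheses L.1 and L.2 imply \ref{H1} and \ref{H2}. Hypothesis L.3 gives dyadic clusters with $|a_j-a_k|+|\omega_j-\omega_k|\gtrsim|a_j|^\delta$ for $j,k$ in different clusters. A chain with $D\delta>\beta>1$ cannot leave such a cluster, so \ref{H3} holds.

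We now give a criterion for \ref{H3} which also applies to $\beta=1$.

\begin{hyp}{S}[Steepness]\label{HS}
A compact subset $\Theta$ of the unit sphere of $\R^d$ contains $a_j/|a_j|$ for large $j$, and for some $\theta\in(0,1]$
\[
\omega_j=h(a_j)^\beta+h_1(a_j)+O(|a_j|^{\beta-1-\theta}).
\]
Here $h>0$ and $h_1$ are smooth on a conic neighbourhood of $\Theta$, and homogeneous of degrees $1$ and $\beta-1$. Moreover $h$ is steep: there are $B,\alpha,\xi_0>0$ such that, for every $x\in\Theta$ and every subspace $E\ne0$ orthogonal to $\nabla h(x)$,
\begin{equation}\label{steep}
\max_{0\le t\le\xi}\ \min_{e\in E,\,|e|=1}\big|\nabla h(x+te)|_E\big|\ge B\xi^\alpha\qquad(0<\xi\le\xi_0).
\end{equation}
\end{hyp}

Here $v|_E$ is the restriction to $E$ of the linear form defined by $v$.

\begin{hyp}{W}[No radial resonance]\label{HW}
For every $q$ there is $\tau$ such that, for large $K$,
\begin{equation}\label{W}
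\min_{x\in\Theta}\Big(\dist\big(x,\operatorname{span}(k_1,\dots,k_p)\big)+\sum_{i=1}^p|k_i\cdot\nabla h(x)-\varpi_i|\Big)\ge K^{-\tau}
\end{equation}
for all linearly independent $k_1,\dots,k_p\in\Z^d$ with $|k_i|\le K$ and all $\varpi_1,\dots,\varpi_p\in\cF_{q,K}$.
\end{hyp}

When $h^2$ is a quadratic form, \ref{HW} plays the role of the quadratic Diophantine conditions of \cite{BB}.

\begin{theorem}\label{geom}
Assume \ref{H0} and \ref{HS}. Then \ref{H3} holds if $\beta>1$. It also holds if $\beta=1$ and \ref{HW} is satisfied.
\end{theorem}

The proof is in Appendix \ref{appA}. The case $\beta>1$ is a variant of the steepness criterion of \cite{BL,BFLM}. Since L.1 reads $\omega_a=C_1|a|^\beta+O(1)$, it shows that L.3 can be deleted from the theorem of \cite{BFLM}. For $\beta\le1$ an additional assumption is needed, as we now state.

\begin{definition}
Equation \eqref{eq} is \emph{strongly unstable} if, for every $s\ge300$ and along a sequence $\e\to0$, there are smooth data with $\|u_0\|_s\le2\e$ whose solutions satisfy $\|u(t)\|_s>1$ at some time $0<t\le\e^{-325}$.
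\end{definition}

\begin{theorem}\label{circle}
For every $\beta\in(0,1]$ there is a strongly unstable equation on the circle, with $\omega_a=|a|^\beta+O(1)$, which satisfies \ref{H0}, \ref{HP}, and \ref{H2} with bands of one element. For $\beta=1$ it also satisfies \ref{HS}. Hence neither \ref{HW} nor \eqref{lip} can be omitted.
\end{theorem}

\section{Applications}

From now on, in the applications, $-\Delta e_j=\lambda_je_j$ and $e_0=1$.

\subsection{Manifolds}

On every $M$, the labels $a_j=\lfloor\sqrt{\lambda_j}\rfloor\in\Z$ satisfy \ref{H0}. Property (iii) follows from the bound $\|\operatorname{ad}_I^pf\|_{L^2\to L^2}\lesssim\|f\|_{p+\nu}$, which holds for any pseudodifferential operator $I$ of order one \cite[proof of Proposition 1.2.1]{DS2}.

We call $M$ \emph{steep} if it has an eigenbasis with labels satisfying \ref{H0} and
\[
\lambda_j=h(a_j)^2+h_2(a_j)+O(1),
\]
where $h$ and $\Theta$ are as in \ref{HS} and $h_2$ is smooth and homogeneous of degree one. We call $M$ \emph{quadratic} if $h^2$ is a positive definite quadratic form and $h_2$ is linear; then \eqref{steep} holds on the whole sphere with $\alpha=1$.

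\begin{itemize}
\item[1.] {\bf Flat tori, Lie groups and homogeneous spaces.} Let $M=G/H$, with $G$ compact and connected and the metric induced by a bi-invariant one. Label the isotypic components by their highest weights. Then $\lambda_j=|a_j+\rho|^2-|\rho|^2$, where $\rho$ is half the sum of the positive roots. Moreover $\Pi_a(\Pi_cf)\Pi_b=0$ unless $|a-b|\lesssim|c|$ (see \cite{BP}), which gives \ref{H0}(iii). So $M$ is quadratic.

\item[2.] {\bf Zoll manifolds and products.} On a Zoll manifold $\sqrt{\lambda_j}=c(a_j+\kappa)+O(1/a_j)$ with $a_j\in\Z$ \cite{CdV1}, so it is quadratic. Products of quadratic manifolds are quadratic: to get \ref{H0}(iii), apply it in the factor where the labels differ most.

\item[3.] {\bf Rotation invariant surfaces.} Consider an analytic surface of revolution, diffeomorphic to the sphere, whose distance to the axis has along a meridian a single critical point, a nondegenerate maximum $r_0$. Its metric can be written as
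\[
f(\cos\varphi)^2d\varphi^2+r_0^2\sin^2\varphi\,d\phi^2,\qquad f(x)=r_0+(1-x^2)f_1(x),
\]
with $f_1$ analytic on $[-1,1]$. By \cite{CdV2} the Laplacian is a function of two commuting pseudodifferential actions, with simple joint eigenvalues $(a^1,a^2+\frac12)$, $|a^1|\le a^2$. Moreover $\lambda_j=h(a^1_j,a^2_j+\frac12)^2+O(1)$, where $\{h=1\}$ is the curve of the classical actions of unit speed geodesics. This \emph{action curve} is $\{(r_0c,\mathcal I(c)):|c|\le1\}$, with
\begin{align*}
\mathcal I(c)&=r_0|c|+\frac1\pi\int_{x^2\le1-c^2}\frac{\sqrt{1-c^2-x^2}}{1-x^2}f(x)\,dx\\
&=r_0+\frac{1-c^2}\pi\int_{-1}^1\sqrt{1-y^2}\,f_1\big(y\sqrt{1-c^2}\big)\,dy .
\end{align*}
Only the even part of $f_1$ contributes, so $h$ is analytic near the closed arc $\Theta=\{|x^1|\le x^2\}$. If $\mathcal I$ is constant the surface is Zoll. Otherwise the curve has contact of bounded order with its tangents, which gives \eqref{steep}. So all these surfaces are steep.

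For an ellipsoid with semiaxes $r_0,r_0,r_1$, $r_1\ne r_0$, the action curve is not algebraic. Indeed $f^2=r_1^2(1-x^2/w_0)$ with $w_0=r_1^2/(r_1^2-r_0^2)$, and $f_1=(r_1^2-r_0^2)/(f+r_0)$. The coefficient of $x^{2k}$ in $f_1$ is asymptotic to a nonzero multiple of $w_0^{-k}k^{-3/2}$. Hence that of $(1-c^2)^k$ in $\mathcal I$ is asymptotic to a nonzero multiple of $w_0^{-k}k^{-3}$. A negative integer exponent cannot occur for an algebraic function \cite[Theorem D]{Fla}.
\end{itemize}

\subsection{Models}

\subsubsection{Schr\"odinger equations of any order with a spectral multiplier}

For $n_0>0$ let $\cV_{n_0}$ be the set of real sequences with $|V_j|\le\frac18(1+\lambda_j)^{-n_0}$, with the product of the uniform probability measures. Put $Ve_j=V_je_j$, fix $m>0$, and consider
\begin{equation}\label{nls}
\im\dot u=(m-\Delta)^{\beta/2}u+Vu+\nabla_{\bar u}P(u).
\end{equation}

\begin{theorem}\label{thnls}
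Assume one of the following:
\begin{itemize}
\item[(a)] $0<\beta<1$, and $M$ and its eigenbasis are arbitrary;
\item[(b)] $\beta\ge1$, and $M$ is steep, with its labelled eigenbasis.
\end{itemize}
Then, for almost every $V\in\cV_{n_0}$ and every $P$ satisfying \ref{HP}, the conclusion of Theorem \ref{main} holds for \eqref{nls}.
\end{theorem}

\subsubsection{Klein--Gordon equation}

Let $F$ be smooth and real, with a zero of order at least three at $\psi=0$. Consider real solutions of
\begin{equation}\label{kg}
\psi_{tt}-\Delta\psi+m\psi=-\partial_\psi F(x,\psi).
\end{equation}

\begin{theorem}\label{thkg}
Let $M$ be a rotation invariant surface as above whose action curve is not contained in an algebraic curve, or a quadratic manifold. For almost every $m>0$, the conclusion of Theorem \ref{main} holds for \eqref{kg} in the norm $\|\psi\|_{s+1/2}+\|\psi_t\|_{s-1/2}$.
\end{theorem}

\subsubsection{Instability on nilmanifolds}

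Let $\mathbb H$ be $\R^3$ with the product $(x,y,z)(\tilde x,\tilde y,\tilde z)=(x+\tilde x,y+\tilde y,z+\tilde z+x\tilde y)$. Give it the left invariant metric for which $\partial_x$, $\partial_y+x\partial_z$, $\partial_z$ are orthonormal. Let $\mathcal O=\Z[\sqrt2]$, with Galois conjugation $a\mapsto a'$, and embed $\mathbb H(\mathcal O)$ in $\mathbb H\times\mathbb H$ by $\gamma\mapsto(\gamma,\gamma')$. We get two compact manifolds,
\[
M_3=\mathbb H(\Z)\backslash\mathbb H,\qquad M_6=\mathbb H(\mathcal O)\backslash(\mathbb H\times\mathbb H).
\]

\begin{theorem}\label{thnil}
Let $\beta=2$, $m=2\pi$ and $n_0\ge40$. On each of $M_3$ and $M_6$ there are an eigenbasis and a polynomial $P$ satisfying \ref{HP} for which the following holds.
\begin{itemize}
\item[(a)] On $M_6$, equation \eqref{nls} is strongly unstable for every $V\in\cV_{n_0}$.
\item[(b)] On $M_3$, it is strongly unstable for every $V\in\cV_{n_0}$ with $V_0=0$.
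\end{itemize}
In both cases \ref{H0}, \ref{H1} and \ref{H2} hold for almost all these $V$.
\end{theorem}

\section{Functional setting}

\subsection{Phase space}

Put $s_0=\nu+d+n+1$ and $X=\nabla_{\bar u}P$. For $s\ge s_0$, the map $X$ is smooth near the origin of $H^s$, with values in $H^s$, and $\|X(u)\|_s\lesssim\|u\|_s^2$. So \eqref{eq} is locally well posed.

We write $\mathbf u=(u,\bar u)$, $\mathbf X=(X,\bar X)$, and $\bar A\bar u=\overline{Au}$ for an operator $A$. Put $D_t=\im\partial_t$ and
\[
\Sigma=\operatorname{diag}(1,-1),\qquad\Omega=\operatorname{diag}(H_L,-\bar H_L),\qquad\mathbf S=\operatorname{diag}(\mathsf S,\bar{\mathsf S}).
\]
Then \eqref{eq} reads $(D_t-\Omega)\mathbf u=\Sigma\mathbf X(u)$. We call $(e_j,0)$ the \emph{positive modes} and $(0,\bar e_j)$ the \emph{negative modes}. A mode $\iota$ is an eigenvector of $\Omega$ with eigenvalue $\Omega_\iota=\pm\omega_j$. We let $\Pi_a$ act on both components. By \ref{H0} each mode has a label, and the labels of $e_j$ and $\bar e_j$ have comparable size.

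\subsection{Paralinearization}

Given $u$, let $v=\mathsf Su$. Then $X(u)=\mathsf Sg(v,x)$, where
\[
g(\zeta,x)=\partial_{\bar\zeta}F(N(v),\zeta,x)+\zeta\int_M\partial_NF(N(v),v(y),y)\,dy .
\]
Let $Q(u)$ be the Jacobian matrix of $\mathbf g=(g,\bar g)$ with respect to $(\zeta,\bar\zeta)$, evaluated at $\zeta=v(x)$. It is a Hermitian matrix function on $M$. The map $Q$ is smooth from a neighbourhood of the origin of $H^s$ to $H^s$. We have $Q(0)=0$, because $Q(0)$ is the Hessian of $P_0$ at the origin. Define
\[
\Op_K(Q)=\sum_{|a-b|\le K}\Pi_a\mathbf SQ\mathbf S\Pi_b .
\]
This operator is selfadjoint when $Q$ is Hermitian. By \ref{H0}(iii) and Schur's test, $\Pi^{>2K}\Op_K(Q)$ has norm $\lesssim_s\|Q\|_{s_0}$ on each $H^s$, $s\ge0$. The next lemma is a form of Bony's theorem \cite{Bony}.

\begin{lemma}\label{para}
If $s\ge3s_0$, $\|u\|_s$ is small and $K$ is large, then
\[
\big\|\Pi^{>2K}\big(\mathbf X(u)-\Op_K(Q(u))\mathbf u\big)\big\|_s\lesssim_sK^{-s/4}.
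\]
\end{lemma}

\begin{proof}
For $\Lambda=2K,4K,\dots$ let $\Delta_\Lambda$ be the projector on $\Lambda<\jp a\le2\Lambda$. Put $v'=\Pi^{\le\Lambda^{3/4}}v$ and $v''=v-v'$. By Taylor's formula,
\[
\mathbf g(v)=\mathbf g(v')+Q(u)\mathbf v''+O(|v''|^2).
\]
Moser's estimate gives $\|\mathbf g(v')\|_{2s}\lesssim1+\|v'\|_{2s}\lesssim\Lambda^{3s/4}$, so $\|\Delta_\Lambda\mathbf g(v')\|_s\lesssim\Lambda^{-s/4}$. The quadratic term contributes at most $C\Lambda^s\|v''\|_{s_0}\|v''\|_0\lesssim\Lambda^{-s/2+3s_0/4}\le\Lambda^{-s/4}$. These bounds can be summed over $\Lambda$.

It remains to consider $\Pi_aQ(u)\Pi_b\mathbf v''$ with $\Lambda<\jp a\le2\Lambda$. If $|a-b|\le K$, then $\Pi_b\mathbf v''=\Pi_b\mathbf v$, and these terms give $\Op_K$. In all nonzero terms $\jp b\gtrsim\jp a^{3/4}$, and therefore $\jp a/\jp b\lesssim\jp{a-b}^{1/4}$. By \ref{H0}(iii) with $p=\lfloor s-\nu\rfloor$,
\[
\jp a^s\|\Pi_aQ(u)\Pi_b\mathbf v''\|_0\lesssim\jp{a-b}^{-3s/4+\nu+1}\jp b^s\|\Pi_b\mathbf v\|_0 .
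\]
Schur's test bounds the sum over $|a-b|>K$ by $CK^{-3s/4+\nu+1+d}\le CK^{-s/4}$.
\end{proof}

\subsection{The bootstrap assumption}

In Sections \ref{low} and \ref{high} we fix $r$ and a solution with
\begin{equation}\label{boot}
\|u(0)\|_s=\e,\qquad\|u(t)\|_s\le C_*\e\quad\text{on }[0,T],\qquad T\le\e^{-r}.
\end{equation}
By the local theory it extends to $I=[-\e^{-3/4},T+\e^{-3/4}]$ with $\|u(t)\|_s\le2C_*\e$. Implicit constants may depend on $r,s,C_*$, and $\e$ is small in terms of these. Constants called $C_s$ do not depend on $C_*$. The exponents $c,q,\tau,D,R,R_1,R_2$ never depend on $s$ or $C_*$.

\section{The normal form lemma for the low modes}\label{low}

\begin{lemma}\label{nf}
Let $R_1\ge2$ be an integer, let $s$ be large in terms of $R_1$, and put $K_1=\e^{-2R_1/s}$. On the range of $\Pi^{\le K_1}$ there are a canonical map $\cT$, with $\cT(0)=0$, and a real polynomial $Z$ with the following properties.
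\begin{itemize}
\item[(i)] $Z$ is a sum of monomials $z^\mu\bar z^{\mu'}$ of degrees $3,\dots,2R_1+1$ with $\mu-\mu'$ resonant. The sum of the moduli of its coefficients is at most $\e^{-1/4}$.
\item[(ii)] $\cT$ extends holomorphically to the ball of radius $\e^{1/2}$ of the complexified space, in the norm $\|\cdot\|_{s_0}$, and $\|d\cT\|\le2$ there.
\item[(iii)] On $I$, the function $z=\cT^{-1}(\Pi^{\le K_1}u)$ satisfies
\begin{equation}\label{zeq}
\|z-\Pi^{\le K_1}u\|_s\le\e^{3/2},\qquad\|\im\dot z-H_Lz-\nabla_{\bar z}Z(z)\|_{s_0}\lesssim\e^{R_1}.
\end{equation}
\end{itemize}
\end{lemma}

\begin{proof}
We have $\|\Pi^{>K_1}u\|_{s_0}\lesssim\e^{R_1}$. Hence, up to an error $O(\e^{R_1})$ in $H^{s_0}$, the function $\Pi^{\le K_1}u$ solves the finite dimensional system with Hamiltonian $H_0+P_1$. Here $H_0=\sum\omega_j|z_j|^2$, and $P_1$ is the restriction of the Taylor polynomial of $P$ of degree $2R_1+1$.

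Call a polynomial of order at least three \emph{admissible} if the multilinear maps defining its Hamiltonian vector field have norms $\lesssim K_1^c$ both in $H^{s_0}$ and in $H^s$, with $c$ depending only on $R_1$. The polynomial $P_1$ is admissible. Poisson brackets of admissible polynomials are admissible, since their vector fields are Lie brackets.

If $A$ is admissible, the sum of its monomials with $\mu-\mu'=\ell$ is
\[
A_\ell(z)=\int A\big((e^{\im\varphi_j}z_j)_j\big)e^{-\im\ell\cdot\varphi}d\varphi ,
\]
with $d\varphi$ the Haar probability measure. The rotations are symplectic isometries, so $A_\ell$ obeys the same bounds as $A$. There are $O(K_1^{n(2R_1+1)})$ relevant values of $\ell$. By \ref{H2}, the sum of $\im A_\ell/(\ell\cdot\omega)$ over nonresonant $\ell$ is admissible. Up to sign, it is the solution of the homological equation.

The classical Birkhoff algorithm therefore produces admissible generators of degrees $3,\dots,2R_1+1$ and an admissible resonant $Z$. If $\cT$ is the composition of the time one flows of the generators, then $(H_0+P_1)\circ\cT-H_0-Z$ vanishes to order $2R_1+2$.

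For $s$ large, each of the finitely many bounds $CK_1^c$ that occur is less than $\e^{-1/4}$. This gives (i). On complex balls of radius $4\e^{1/2}$, in either norm, the fields of the generators are $O(\e^{-1/4}\|z\|^2)$ and their differentials are $O(\e^{1/4})$. This gives (ii), the same bound for $d\cT^{-1}$, and the first part of \eqref{zeq}. The transformed vector field is holomorphic on the ball in (ii), and bounded there by $CK_1^\beta\e^{1/2}\le1$. By Cauchy's estimates, for $\|z\|_{s_0}\lesssim\e$ it differs from its Taylor polynomial of degree $2R_1$ by $O(\e^{R_1})$. This gives the second part of \eqref{zeq}.
\end{proof}

\begin{corollary}\label{lowcor}
Let $R_2\ge1$ be an integer and $N_1=\e^{-R_2/s}$. If $s$ is large in terms of $r,R_2$, then $\|\Pi^{\le N_1}u(t)\|_s\le C_s\e$ on $[0,T]$.
\end{corollary}

\begin{proof}
Take $R_1=2R_2+r+2$, so that $K_1\ge N_1$. For a band $B$ put $J_B=\sum_{j\in B}|z_j|^2$ and $m_B=\min_{j\in B}\jp{a_j}$. The $J_B$ commute with $H_0+Z$. So \eqref{zeq} gives $\sum_B|J_B(t)-J_B(0)|\lesssim\e^{R_1+1-r}=N_1^{-2s}\e^3$. Therefore
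\[
\|\Pi^{\le N_1}z(t)\|_s^2\le C_s\sum_{m_B\le N_1}m_B^{2s}J_B(t)\le C_s\|z(0)\|_s^2+O(\e^3),
\]
and we return to $u$ by \eqref{zeq}.
\end{proof}

\begin{corollary}\label{qp}
If every band has one element, there are $\tilde\omega_j$ with $|\tilde\omega_j-\omega_j|\le\e$ such that $z^\flat_j(t)=e^{-\im\tilde\omega_jt}z_j(0)$ satisfies $\|z-z^\flat\|_{s_0}\lesssim\e^{R_1-2r}$ on $I$.
\end{corollary}

\begin{proof}
Now $Z$ is a polynomial in the $|z_j|^2$, so $\partial_{\bar z_j}Z=Z_j(z)z_j$ with $Z_j$ real. For $\|z\|_0\lesssim\e$, Lemma \ref{nf}(i) shows that $|Z_j|\le\e$ and that $Z_j$ is a $1$-Lipschitz function of $(|z_k|)_k\in\ell^2$. By \eqref{zeq} this sequence varies by $O(\e^{R_1-r})$ on $I$. Put $\tilde\omega_j=\omega_j+Z_j(z(0))$ and integrate \eqref{zeq} again.
\end{proof}

\section{From the normal form to almost global stability}\label{high}

We turn to the high modes. Put
\[
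R=r+2,\qquad\eta=\e^{1/2},\qquad K=\e^{-4R/s}.
\]

\subsection{Frequencies in time}

The \emph{spectrum} of a bounded function of $t\in\R$ is the support of its Fourier transform, normalized so that $e^{-\im\lambda t}$ has spectrum $\{\lambda\}$. We write $f=O_{s'}(\rho)$ if
\[
\|f(t)\|_{s'}\lesssim\rho\,\big(1+\eta\dist(t,[0,T])\big)^{4R}\qquad\text{for all }t\in\R .
\]
Let $\tilde u$ be $u$ multiplied by a smooth cutoff in time, supported in $I$ and equal to one within distance $\frac12\e^{-3/4}$ of $[0,T]$. A function which is $O(1)$ in $H^{s'}$ and vanishes within that distance is $O_{s'}(\e^R)$. In particular
\begin{equation}\label{cut}
(D_t-H_L)\tilde u=X(\tilde u)+O_s(\e^R).
\end{equation}

Fix $\chi\in C_c^\infty(-1,1)$ equal to one near $0$, and define
\[
\cP=\chi\Big(\frac{D_t-\Omega}\eta\Big),\qquad G=\frac{1-\cP}{D_t-\Omega}.
\]
These operators are the convolutions with $\eta\,\kappa_1(\eta t)e^{-\im t\Omega}$ and $\kappa_2(\eta t)e^{-\im t\Omega}$, where $\kappa_1,\kappa_2$ are bounded and rapidly decreasing. So $\cP$ and $\eta G$ preserve both uniform bounds in $H^{s'}$ and bounds of the form $O_{s'}(\rho)$. They act on each mode separately and do not enlarge spectra. We use the same letters for their action on the first component.

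\begin{lemma}\label{coef}
There is $q=q(r)$ such that, for $s$ large, there is a Hermitian matrix function $Q^\flat(t,x)$ with spectrum in $\cF_{q,K}+[-q\eta,q\eta]$ and
\[
\sup_t\|Q^\flat(t)\|_{s_0}\lesssim\e,\qquad Q(\tilde u)-Q^\flat=O_{s_0}(\e^{R-1}).
\]
Under \ref{H4} one can take $Q^\flat(t)=\sum_{\ell\in\cL_{q,K}}Q_\ell e^{-\im\ell\cdot\tilde\omega t}$, with $|\tilde\omega_j-\omega_j|\le\e$.
\end{lemma}

\begin{proof}
Let $X_R$ and $Q_R$ be the Taylor polynomials of degree $R$ of $X$ and $Q$ in $H^{s_0}$. Apply $G$ to \eqref{cut}. Since $K^{s_0-s}\le\e^R$, we get
\[
\tilde u=\Pi^{\le K}\cP\tilde u+GX_R(\tilde u)+O_{s_0}(\e^{R-1}).
\]
Put $u^{(0)}=0$ and $u^{(l+1)}=\Pi^{\le K}\cP\tilde u+GX_R(u^{(l)})$. These functions are uniformly $O(\e)$ in $H^{s_0}$, and on such functions $GX_R$ has Lipschitz constant $O(\e^{1/2})$. Hence $\tilde u-u^{(2R)}=O_{s_0}(\e^{R-1})$. The spectrum of $u^{(1)}$ lies in $\cF_{1,K}+[-\eta,\eta]$. Products add spectra and conjugation reverses them. So $Q^\flat=Q_R(u^{(2R)})$ has the required properties.

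Under \ref{H4}, use instead Lemma \ref{nf} and Corollary \ref{qp} with $R_1=3R$. They give $\|u-\cT(\Pi^{\le K}z^\flat)\|_{s_0}\lesssim\e^R$ on $I$. Let $Q^\flat(t)$ be the Taylor polynomial of degree $q=2R$ of $Q_R\circ\cT$, evaluated at $\Pi^{\le K}z^\flat(t)$. By Lemma \ref{nf}(ii) and Cauchy's estimates, it differs from $Q_R(\cT(\Pi^{\le K}z^\flat(t)))$ by $O(\e^R)$ for all $t\in\R$.
\end{proof}

\subsection{The high modes}

\begin{proposition}\label{highprop}
There is an integer $R_2=R_2(r)$ such that, for $s$ large and $N_1=\e^{-R_2/s}$, one has $\|\Pi^{>N_1}u(t)\|_s\le C_s\e$ on $[0,T]$.
\end{proposition}

\begin{proof}
Put $q'=(2R+1)q$ and $K'=(2R+2)K$. Under \ref{H3}, let $D$ be the exponent associated with $q'$. Under \ref{H4}, let $D=(\tau+2)/\theta$, where $\tau\ge0$ is associated with $q'$ by \ref{H2}. Put $N_0=2(K')^D$. We take $s>8RD$, so that $(q'+2)\eta\le(K')^{-D}$.

\smallskip\noindent{\bf Step 1: the linear equation.} Let
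\[
U=\Pi^{>N_0}(\tilde u,\bar{\tilde u}),\qquad\cA(t)=\Sigma\,\Pi^{>N_0}\Op_K(Q^\flat(t))\,\Pi^{>N_0}.
\]
The operator $\cA$ has norm $O(\e)$ on $H^s$ and on $L^2$. It moves labels by at most $K$, and $\Sigma\cA$ is selfadjoint. Since $K^{-s/4}=\e^R$, Lemmas \ref{para} and \ref{coef} give
\begin{equation}\label{lin}
(D_t-\Omega-\cA)U=\cE+\cE',\qquad\cE=O_s(\e^R).
\end{equation}
Here $\cE'$ is the contribution of $\Pi^{\le N_0}(\tilde u,\bar{\tilde u})$. It is bounded and has only labels with $\jp a\le N_0+K$.

\smallskip\noindent{\bf Step 2: reduction.} Define
\[
U_0=\cP U,\qquad\cN=\sum_{l=0}^{2R}(G\cA)^l,\qquad\cZ=\cP\cA\cN .
\]
Note that $G\cA$ has norm $O(\e^{1/2})$. Applying $G$ to \eqref{lin} gives
\begin{equation}\label{UU0}
U=U_0+G\cA U+G(\cE+\cE'),
\end{equation}
and hence $U=\cN U_0+(G\cA)^{2R+1}U+\cN G(\cE+\cE')$. Apply $\cP$ to \eqref{lin} and insert this formula. We obtain
\begin{equation}\label{red}
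\Pi^{>2N_0}(D_t-\Omega-\cZ)U_0=O_s(\e^R),
\end{equation}
because the terms containing $\cE'$ have labels with $\jp a\le N_0+K'\le2N_0$. Also, from $(D_t-\Omega)G=1-\cP$ we get the identity
\begin{equation}\label{ident}
(D_t-\Omega-\cA)\cN=D_t-\Omega-\cZ-(1-\cP)\cA(G\cA)^{2R}.
\end{equation}

Call a function \emph{localized} if its component on each mode $\iota$ has spectrum in $\Omega_\iota+[-\eta,\eta]$. Every function in the range of $\cP$ is localized. Suppose that $\cZ$, acting on localized functions, couples a mode $\iota$ to a mode $\iota'$. Then both labels satisfy $\jp a>N_0$, they differ by at most $K'$, and by Lemma \ref{coef}
\begin{equation}\label{link}
\dist(\Omega_{\iota'}-\Omega_\iota,\cF_{q',K})\le(q'+2)\eta\le(K')^{-D}.
\end{equation}
The elements of $\cF_{q',K}$ are $O(K^\beta)$, while $|\Omega_\iota|\gtrsim N_0^\beta$. So positive and negative modes are not coupled.

\smallskip\noindent{\bf Step 3: a weight commuting with $\cZ$.} We construct numbers $w_j\ge0$ with
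\begin{equation}\label{wj}
w_j\le C_s\jp{a_j}^s,\qquad w_j=0\ \text{ if }\jp{a_j}\le2N_0,\qquad w_j\ge C_s^{-1}\jp{a_j}^s\ \text{ if }\jp{a_j}>CN_0 .
\end{equation}
Let $w^0$ multiply the positive modes by $w_j$ and the negative modes by zero. We also construct an operator $w$ with the following properties.
\begin{itemize}
\item It acts on each mode as a Fourier multiplier in time. It vanishes on the negative modes and on the labels with $\jp a\le2N_0$.
\item It maps $O_s(\rho)$ to $O_0(\rho)$.
\item If $f=O_s(\rho)$ is localized, then $w\cZ f=\cZ wf$ and $(w-w^0)f=O_0(\eta\rho)$.
\end{itemize}

\emph{Under \ref{H3}.} For $\jp{a_j}>N_0$, let $m_j$ be the minimum of $\jp{a_k}$ over all $k$ joined to $j$ by a $(q',K',D)$-chain. Put $w_j=m_j^s$ if $m_j>2N_0$, and $w_j=0$ for all other $j$. Take $w=w^0$. Then \eqref{wj} follows from \ref{H3}. By \eqref{link}, coupled modes have the same weight, so $w$ commutes with $\cZ$ on localized functions.

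\emph{Under \ref{H4}.} Expanding $Q^\flat$, write $\cZ=\sum_{\ell\in\cL_{q',K}}\cZ_\ell$, where $\cZ_\ell$ is $e^{-\im\ell\cdot\tilde\omega t}$ times a convolution in time. Suppose that $\cZ_\ell$, acting on localized functions, couples two positive modes $j,k$. By \eqref{lip},
\[
|\ell\cdot\omega|\le|\omega_j-\omega_k|+(q'+2)\eta\lesssim K'N_0^{-\theta}+(K')^{-D}\lesssim K^{-\tau-1}.
\]
By \ref{H2} this forces $\ell=0$. Thus, on localized functions carried by the positive modes, $\cZ$ is a convolution in time. It therefore commutes with every function of $D_t$ which is the same on all these modes.

Choose $\Lambda_0\sim N_0^\beta$ such that $\omega_j\le\Lambda_0-1$ when $\jp{a_j}\le2N_0$. Let $\phi(\lambda)=\lambda^{s/\beta}\phi_0(\lambda/\Lambda_0)$, where $0\le\phi_0\le1$ is smooth, vanishes on $(-\infty,1]$ and equals one on $[2,\infty)$. Let $\chi_1\in C_c^\infty(-2,2)$ equal one on $[-1,1]$. On the positive modes put
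\[
w=\phi(D_t)\,\chi_1\Big(\frac{D_t-\Omega}\eta\Big),\qquad w_j=\phi(\omega_j).
\]
On localized functions $w=\phi(D_t)$, which gives the commutation. All derivatives of $\lambda\mapsto(\phi(\omega_j+\eta\lambda)-\phi(\omega_j))\chi_1(\lambda)$ are $O(\eta\jp{a_j}^s)$. So the convolution kernel of $w-w^0\chi_1((D_t-\Omega)/\eta)$ has norm $O(\eta^2(1+\eta|t|)^{-4R-2})$ from $H^s$ to $L^2$. This gives the other properties.

\smallskip\noindent{\bf Step 4: the almost conserved quantity.} Put $Y=\cN wU_0=O_0(\e)$. By \eqref{ident}, Step 3 and \eqref{red},
\[
(D_t-\Omega-\cA)Y=w(D_t-\Omega-\cZ)U_0+O_0(\e^R)=O_0(\e^R).
\]
Both $\Sigma\Omega$ and $\Sigma\cA$ are selfadjoint. Hence $\langle\Sigma Y,Y\rangle_{L^2}$ varies by $O(T\e^{R+1})=O(\e^3)$ on $[0,T]$. By Step 3, \eqref{UU0} and $w^0G\cE'=0$, we have $Y=w^0U+O_0(\e^{3/2})$. Since $w^0U$ has only positive modes,
\[
\sum_jw_j^2|u_j(t)|^2=\sum_jw_j^2|u_j(0)|^2+O(\e^{5/2})\qquad\text{on }[0,T].
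\]
By \eqref{wj}, the claim holds with any integer $R_2\ge4R(D+1)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Take $R_2$ from Proposition \ref{highprop} and apply Corollary \ref{lowcor}. For $s\ge s_r$ and $\e$ small, \eqref{boot} implies $\|u(t)\|_s\le C_s\e$ on $[0,T]$, with $C_s\ge1$ independent of $C_*$ and $T$. Choose $C_*=2C_s$. By continuity and the local theory, the solution exists and obeys this bound up to time $\e^{-r}$. Negative times are treated in the same way.
\end{proof}

\section{Proof of the results on the applications}

We use the following case of Yomdin's quantitative Sard theorem \cite[Theorem 1.1]{Yom}.

\begin{theorem}[Yomdin]\label{sard}
Let $f$ be a real function of class $C^{2d}$ on a ball of $\R^p$, $p\le d$, and let $0<\sigma<1$. Then $f(\{|\nabla f|\le\sigma\})$ can be covered by $C\sigma^{-1/2}$ intervals of length $\sigma$. The constant $C$ depends only on $d$ and on upper bounds for the radius and for $\|f\|_{C^{2d}}$.
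\end{theorem}

We apply it to restrictions to affine subspaces of $h$, or of $h$ minus a bounded linear form, at points of a fixed compact subset of the domain of $h$. Multiplying $h$ by a cutoff shows that the constant is then uniform.

We also use an elementary fact. If $k_1,\dots,k_p\in\Z^d$ are independent, with $|k_i|\le K$ and span $\cM$, their Gram determinant is at least one. Hence every linear form $L$ on $\cM$ satisfies
\begin{equation}\label{gram}
|L|\le K^{d-1}\sum_i|L(k_i)|.
\end{equation}

\subsection{Schr\"odinger equations: proof of Theorem \ref{thnls}}

For $0\ne\ell\in\cL_{q,K}$, the event $|\ell\cdot\omega|<K^{-\tau}$ has probability $O(K^{2n_0-\tau})$, and $\#\cL_{q,K}\lesssim K^{nq}$. By the Borel--Cantelli lemma along integer $K$, \ref{H2} holds almost surely with bands of one element.

In case (a) take $a_j=\lfloor\sqrt{\lambda_j}\rfloor$. Then \eqref{lip} holds with $\theta=\min(1-\beta,2n_0)$, and Theorem \ref{main} applies.

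In case (b), \ref{HS} holds with $h_1=\frac\beta2h^{\beta-2}h_2$. By Theorem \ref{geom}, it remains to prove \ref{HW} when $\beta=1$. Fix $k_1,\dots,k_p$ with span $\cM$, and $\ell_1,\dots,\ell_p\in\cL_{q,K}$. Let $\omega'$ be the vector of the at most $dq$ frequencies involved. Define a linear form $L_{\omega'}$ on $\cM$ by $L_{\omega'}(k_i)=\ell_i\cdot\omega$. It depends linearly on $\omega'$.

Suppose that \eqref{W} fails at $x\in\Theta$, and let $x'$ be the projection of $x$ on $\cM$. By \eqref{gram},
\[
\big|\nabla h(x')|_\cM-L_{\omega'}\big|\le\sigma:=CK^{d-\tau}.
\]
Euler's identity gives $L_{\omega'}(x')=h(x')+O(\sigma)$. Thus $L_{\omega'}=t\hat L$, with $|\hat L|=1$, $t\sim1$ and $\hat L(x')\sim1$. The point $y=x'/\hat L(x')$ lies in the affine space $\{\hat L=1\}\subset\cM$. The restriction of $h$ to this space has gradient at most $\sigma$ at $y$, and $t=h(y)+O(\sigma)$. By Theorem \ref{sard}, for fixed $\hat L$ the number $t$ lies in a set of measure $O(\sigma^{1/2})$.

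Along a ray in the space of the $\omega'$, the form $\hat L$ is fixed and $t$ is proportional to $|\omega'|$. Since $|\omega'|\lesssim K$ and $t\sim1$ at bad points, the bad points of each ray have length $O(K\sigma^{1/2})$. The law of $\omega'$ has density $O(K^{2n_0dq})$. Using polar coordinates and summing over the $k_i$ and $\ell_i$, we find that \eqref{W} fails with probability $O(K^{c-\tau/2})$, with $c$ independent of $\tau$. The Borel--Cantelli lemma gives \ref{HW}. \qed

\subsection{Klein--Gordon equation: proof of Theorem \ref{thkg}}

Put $H_L=\sqrt{m-\Delta}$, $\mathsf S=H_L^{-1/2}$ and $u=(H_L^{1/2}\psi+\im H_L^{-1/2}\psi_t)/\sqrt2$. Then \eqref{kg} becomes \eqref{eq} with $P_0(v)=\int F(x,\sqrt2\operatorname{Re}v)\,dx$. Hypotheses \ref{H0}, \ref{H1}, \ref{HS} and \ref{HP} hold. We verify \ref{H2} and \ref{HW} by subanalytic geometry, following an idea of Delort and Szeftel \cite{DS1}.

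We recall three facts on globally subanalytic sets and functions \cite{vdD}. The class is closed under first order definitions. In a family of subsets of $\R$ in this class, the number of components is bounded. A positive function of $T$ in this class is larger than some power $T^{-C}$ for large $T$.

\begin{lemma}\label{loj}
Let $(A_T)_{T\ge1}$ be a globally subanalytic family of compact sets and $J$ a compact interval. Let $\Phi\ge0$ be globally subanalytic and continuous on each $A_T\times J$. Suppose that no function $\Phi(\xi,\cdot)$ vanishes on an interval. Then there is $C$ such that, for large $T$ and all $\xi\in A_T$,
\[
\operatorname{meas}\{m\in J:\Phi(\xi,m)\le T^{-C}\}\le C/T .
\]
\end{lemma}

\begin{proof}
Minimize $\max_{J'}\Phi(\xi,\cdot)$ over $\xi\in A_T$ and over the closed intervals $J'\subset J$ of length $1/T$. The minimum is positive by compactness, and it is globally subanalytic in $T$. So it exceeds $T^{-C}$. The set in question then has boundedly many components, each shorter than $1/T$.
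\end{proof}

In both applications below, the number of parameters $\xi$ to be considered for given $q,K$ is polynomial in $K$. We take $J\subset(0,\infty)$, let $T$ be a large power of $K$, and use the Borel--Cantelli lemma. So we only have to check the hypothesis of the lemma.

Call \emph{root sum} a function $\sum_lc_l\sqrt{\mu_l+m}$ with $\mu_l\ge0$ and scalar or vector coefficients. A root sum is analytic and algebraic in $m>0$. Its modulus tends to $0$ or to $\infty$ as $m\to\infty$.

\smallskip\noindent\emph{Hypothesis \ref{H2}.} By Weyl's law, each interval $[k,k+1]$ contains an interval of length $\gtrsim(1+k)^{-n/2}$ free of eigenvalues $\lambda_j$. Cutting the spectrum at these gaps defines the bands. If $\ell\in\cL_{q,K}$ is nonresonant, $\ell\cdot\omega$ is a root sum with at most $q$ terms, $c_l=\pm1$ and $\mu_l\in[0,T]$. Moreover there is a set $B$ of indexes with
\[
\sum_{l\in B}c_l\ne0,\qquad|\mu_l-\mu_{l'}|\ge1/T\quad(l\in B,\ l'\notin B).
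\]
For fixed signs and $B$, these conditions define $A_T$. Let $\Phi$ be the modulus of the root sum. It vanishes on no interval, because square roots with distinct branch points are linearly independent.

\smallskip\noindent\emph{Hypothesis \ref{HW}.} Now $A_T$ consists of real vectors $k_i$, with $|k_i|\le T$ and Gram determinant at least one, and of the parameters $\mu_l\in[0,T]$ of root sums $\varpi_i$ with fixed signs. Let $\Phi$ be the left side of \eqref{W}. Let $\cM$ be the span of the $k_i$, and define the linear form $L_m$ on $\cM$ by $L_m(k_i)=\varpi_i(m)$. It is a root sum. Suppose that $\Phi$ vanishes on an interval. For each $m$ in it there is $x\in\Theta\cap\cM$ with $L_m=\nabla h(x)|_\cM$.

If $h^2$ is a quadratic form, $L_m$ then has norm one for the dual form of $h^2|_\cM$. By analyticity this holds for all $m>0$, which is impossible for a root sum.

Now let $M$ be a surface of revolution. If $\dim\cM=1$, then $L_m$ takes at most two values on the interval, both nonzero. This is again impossible. If $\dim\cM=2$, then $L_m$ is nonzero, hence nonconstant, and it describes an arc of an algebraic curve $\{\mathcal Q=0\}$ inside $\nabla h(\Theta)$. The analytic function $\mathcal Q\circ\nabla h$ has infinitely many zeros on the compact arc $\Theta$, so it vanishes there. But $\nabla h(\Theta)$ is the dual curve of the action curve. By biduality the action curve is algebraic, against the assumption. \qed

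\subsection{Instability: proof of Theorems \ref{circle} and \ref{thnil}}

We make no attempt to optimize the exponents. With $N=N(u)$, take
\begin{equation}\label{Pex}
P(u)=\frac\varkappa2N^2+N^{120}\int_M(|u|^2-N)^2\big(g_0|u|^2+\operatorname{Re}(g_1u^2)\big)\,dx .
\end{equation}
Let $V\in\cV_{40}$ and $g_*(x)=2\sin2\pi x+2\im\sin4\pi x$. We treat three cases together.
\begin{itemize}
\item[(I)] $M=\R/2\pi\Z$ and $H_Le^{\im ax}=(\frac12+\lfloor|a|^\beta\rfloor+V_a)e^{\im ax}$ with $V_0=0$; $\varkappa=0$, $g_0=2\cos x$, $g_1=4\cos x$.
\item[(II)] $M=M_3$ and $H_L=2\pi-\Delta+V$ with $V_0=0$; $\varkappa=0$, $g_0=0$, $g_1=g_*(x)$.
\item[(III)] $M=M_6$ and $H_L=2\pi-\Delta+V$; $\varkappa=1$, $g_0=0$, $g_1=g_*(x+x')$, where $(x',y',z')$ are the coordinates of the second factor.
\end{itemize}
The proof of \ref{H2} given for Theorem \ref{thnls} applies also when $V_0=0$, because $\omega_0\ne0$. So it remains to prove strong instability. Put
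\[
b=2(\omega_0+\varkappa\e^2),\quad\delta=2\e^{244},\quad k_1=\lceil\e^{-8}\rceil,\quad k_2=k_1^2,\quad T=k_2^5/\delta\sim\e^{-324}.
\]
On the space of functions with zero mean, let $H'=H_L-\omega_0$. Let $\Gamma_0,\Gamma_1,\Gamma_{-1}$ be the multiplications by $g_0$, $g_1/2$, $\bar g_1/2$, followed by the projection on this space. The next lemma is proved in Appendix \ref{appB}.

\begin{lemma}\label{ladder}
For a suitable eigenbasis and along a sequence $\e\to0$, one has $2H'\ge b+\frac12$, and there are basis vectors $f_k$, $k\ge0$, of zero mean with the following properties. The constants are uniform in $\e$, and $\Pi_*$ is the projector on the span of the $f_k$.
\begin{itemize}
\item[(a)] $H'f_k=(\vartheta_k+V'_k)f_k$, with $\vartheta_k$ real and $|V'_k|\le\frac18(1+k)^{-40}$. For some $\gamma\in\{\frac12,1\}$, $\|f_k\|_s\sim k^{\gamma s}$ when $k\ge k_1$.
\item[(b)] For $|l|\le1$, let $J_l$ consist of the entries $(k,k')$ of $\Pi_*\Gamma_l\Pi_*$ with $\vartheta_k-\vartheta_{k'}=lb$. There are operators $B_l=\Pi_*B_l$ of norm $O(\e^{-4})$ on $L^2$ such that
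\[
\Pi_*\Gamma_l=J_l+H'B_l-B_lH'-lbB_l+O(\delta).
\]
\item[(c)] $J=\sum_lJ_l$ is a Hermitian tridiagonal matrix with zero diagonal. Its entries $c_k=J_{k+1,k}$ are bounded, and for $k\ge k_1$ and $p\ge0$
\[
|c_k|\gtrsim k^{-1/4},\qquad\prod_{i=0}^p\Big|\frac{c_{k+2i+1}}{c_{k+2i}}\Big|\lesssim1 .
\]
\end{itemize}
\end{lemma}

We also need a standard fact about divisors.

\begin{lemma}\label{divi}
Let $A$ be a bounded matrix and $\alpha_j,\alpha'_k$ real numbers. Suppose that $A_{jk}=0$ unless $|\alpha_j-\alpha'_k|\ge\rho$. Then the matrix $A_{jk}/(\alpha_j-\alpha'_k)$ has norm $\lesssim\|A\|/\rho$.
\end{lemma}

\begin{proof}
Take $\kappa\in L^1(\R)$ with $\int\kappa(t)e^{\im t\lambda}dt=(1-\chi(\lambda))/\lambda$. The matrix equals $\int\kappa(\rho t)e^{\im t\alpha}Ae^{-\im t\alpha'}dt$.
\end{proof}

Fix $s\ge300$ and take
\[
u_0=\e+\mu f_{k_1},\qquad\mu=\e/\|f_{k_1}\|_s\lesssim\e^{4s}.
\]
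Suppose, for a contradiction, that $\|u(t)\|_s$ does not exceed $1$ before time $T$. Then the solution exists on $[0,T]$.

\smallskip\noindent{\bf Step 1: linearization.} Write $u=\zeta+v$, where $\zeta$ is the mean. We work on the largest interval $[0,T']\subset[0,T]$ on which $\|v\|_0\le2\mu$. There, by interpolation, $\|v\|_{L^\infty}\lesssim\mu^{1/2}$. We have $|u|^2-N=\bar\zeta v+\zeta\bar v+|v|^2-\|v\|_0^2$. So the gradient of the second term of \eqref{Pex} is
\[
2|\zeta|^{240}\big(g_0|\zeta|^2+\operatorname{Re}(g_1\zeta^2)\big)\zeta(\bar\zeta v+\zeta\bar v),
\]
plus a constant function of size $O(\mu)$, plus $O(\mu^{3/2})$ in $L^2$. In particular $\im\dot\zeta=(\omega_0+\varkappa|\zeta|^2)\zeta+O(\mu)$. This gives $|\zeta|=\e+O(\mu T)$, and then $\zeta=\e e^{-\im bt/2}+O(\mu T^2)$. Since $s\ge300$, we have $\mu^{1/2}+\mu T^2\le\delta^2$. Hence $y=e^{\im bt/2}v/\mu$ satisfies, in $L^2$,
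\[
\im\dot y=H'y+\delta\,\Gamma(t)(y+\bar y)+O(\delta^2),\qquad\Gamma(t)=\sum_le^{-\im lbt}\Gamma_l .
\]

\smallskip\noindent{\bf Step 2: averaging.} Since $2H'\ge b+\frac12$, Lemma \ref{divi} gives bounded operators $B'_l$ with $H'B'_l+B'_l\bar H'-lbB'_l=\Gamma_l$. The function $\tilde y=y+\delta\sum_le^{-\im lbt}B'_l\bar y$ satisfies
\[
\im\dot{\tilde y}=(H'+\delta\Gamma(t))\tilde y+O(\delta^2).
\]
The operator $\Gamma(t)$ is selfadjoint and $\delta^2T\to0$. So $\|y\|_0=1+o(1)$, and therefore $T'=T$.

By Lemma \ref{ladder}(b), the function $\hat y=\Pi_*\tilde y+\delta\sum_le^{-\im lbt}B_l\tilde y$ satisfies
\[
\im\dot{\hat y}=H'\hat y+\delta\sum_le^{-\im lbt}J_l\hat y+O(\e^{-4}\delta^2).
\]
Put $\xi_k=e^{\im\vartheta_kt}\langle\hat y,f_k\rangle$ and $J'=J+\operatorname{diag}(V'_k)/\delta$. Then $\im\dot\xi=\delta J'\xi+O(\e^{-4}\delta^2)$. Duhamel's formula gives
\begin{equation}\label{approx}
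|\langle y(t),f_k\rangle|=|\langle e^{-\im\delta tJ'}f_{k_1},f_k\rangle|+O(\e^{160}),\qquad0\le t\le T .
\end{equation}

\smallskip\noindent{\bf Step 3: transport.} We use the transfer matrix argument of Damanik and Tcheremchantsev \cite{DT}. Let $z=\im k_2^{-4}$ and $\psi=(J'-z)^{-1}f_{k_1}$. For $k\ge k_1$ the diagonal entries $d_k$ of $J'-z$ are $O(k_2^{-4})$, by Lemma \ref{ladder}(a). Row $k_1$ of the equation for $\psi$ gives $\|\psi\|_0\gtrsim1$. Taking the imaginary part of $\langle(J'-z)\psi,\psi\rangle$, we get
\[
|\psi_{k_1}|\ge|z|\,\|\psi\|_0^2\gtrsim k_2^{-4}.
\]
The rows $k_1<k\le k_2$ read
\[
\begin{pmatrix}\psi_{k-1}\\ \psi_k\end{pmatrix}=\begin{pmatrix}-d_k/c_{k-1}&-\bar c_k/c_{k-1}\\1&0\end{pmatrix}\begin{pmatrix}\psi_k\\ \psi_{k+1}\end{pmatrix}.
\]
If the $d_k$ are replaced by zero, all products of consecutive matrices are bounded, by Lemma \ref{ladder}(c). Since $\sum_k|d_k/c_{k-1}|\lesssim k_2^{-2}$, the true products are bounded too. Hence $|\psi_k|\gtrsim k_2^{-4}$ for $k=k_2$ or $k=k_2+1$.

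Now $\psi=\im\int_0^\infty e^{-t/k_2^4}e^{-\im tJ'}f_{k_1}dt$, and the part $t>k_2^5$ has norm at most $k_2^4e^{-k_2}$. So there is $t\le k_2^5$ with $|\langle e^{-\im tJ'}f_{k_1},f_k\rangle|\gtrsim k_2^{-8}\sim\e^{128}$. By \eqref{approx}, at time $t/\delta\le T$,
\[
\|u\|_s\gtrsim\mu\,\e^{128}\|f_k\|_s\gtrsim\e^{129}k_1^{s/2}\gtrsim\e^{129-4s}.
\]
For small $\e$ this contradicts $\|u\|_s\le1$. \qed

\appendix

\section{Chains in a steep system. Proof of Theorem \ref{geom}}\label{appA}

Fix $q$. Put $\mathcal G=\cF_{q,K}$ if $\beta=1$, and $\mathcal G=\{0\}$ if $\beta>1$. In both cases \eqref{W} holds, with some $\tau$, for $\varpi_i\in\mathcal G$. For $\beta>1$ this follows from \eqref{gram} and from $x\cdot\nabla h(x)=h(x)\gtrsim1$. We use scales
\[
\rho_i=K^{-D_i},\qquad D_d=1,\qquad D_i=c+2\tau+2\alpha(\tau+D_{i+1})+2\quad(0\le i<d).
\]
Here $\alpha\ge1$ is the exponent in \eqref{steep}, and $c=c(q)$ is fixed in Step 1.

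Consider a $(q,K,D)$-chain and divide its labels by the length of the first one. We show that the resulting points stay within distance $1/4$ of the first one, which gives \ref{H3}. Suppose not, and stop the chain at its first exit from this ball. We call \emph{steps} the differences $k\in\Z^d$ of consecutive labels. By \ref{HS}, a step $k$ from a label $a$ changes the frequency by
\[
\beta h(a)^{\beta-1}k\cdot\nabla h(a)+O(K^2|a|^{\beta-1-\theta}).
\]
The elements of $\cF_{q,K}$ are $O(K^\beta)$. So, if $D$ is large in terms of $D_0$, consecutive points are at distance at most $\rho_0$, and a step $k$ from a point $x$ satisfies
\begin{equation}\label{stepres}
\dist(k\cdot\nabla h(x),\mathcal G)\le\rho_0 .
\end{equation}

\smallskip\noindent{\bf Step 1: a piece with constant resonances.} Let $p_i$ be the least dimension spanned by the steps of a subchain of consecutive points of diameter at least $\rho_i$. Then $1\le p_0\le\dots\le p_d\le d$, so $p_i=p_{i+1}$ for some $i<d$. Choose a subchain of diameter at least $\rho_{i+1}$ whose steps span a space $\cM$ of dimension $p_{i+1}$, and take it minimal for inclusion. Its diameter is at most $2\rho_{i+1}$, and its endpoints $x_*,x^*$ satisfy $|x^*-x_*|\ge\rho_{i+1}$. Let $\gamma\subset x_*+\cM$ be the polygonal line through its points.

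Each vertex $x$ of $\gamma$ belongs to a subchain of $\gamma$ with diameter in $[\rho_i,2\rho_i]$. The steps of this subchain span $\cM$, because $p_i=p_{i+1}$. Choose a basis $(k_l)$ of $\cM$ among them. By \eqref{stepres} there are $\varpi_l\in\mathcal G$ with
\[
|k_l\cdot\nabla h(x)-\varpi_l|\lesssim K\rho_i .
\]
This has two consequences. First, by \eqref{W}, the unit vector $\hat x=x_*/|x_*|$ satisfies
\begin{equation}\label{transv}
\dist(\hat x,\cM)\ge\tfrac12K^{-\tau}.
\end{equation}
Second, by \eqref{gram}, $\nabla h(x)|_\cM$ is within $CK^d\rho_i$ of the linear form determined by the $k_l$ and $\varpi_l$. The number of such forms is bounded by a power of $K$ depending only on $q$. Thus the connected set $\{\nabla h(x)|_\cM:x\in\gamma\}$ is covered by that many balls of radius $CK^d\rho_i$. Its diameter is therefore at most $\sigma:=K^c\rho_i$, with $c=c(q)$.

\smallskip\noindent{\bf Step 2: the radial direction.} Let $L(x)=\nabla h(x_*)\cdot x$ and $f=h-L$. Then $f(x_*)=0$, and $|\nabla f|_\cM|\le\sigma$ on $\gamma$. Since $f(\gamma)$ is an interval, Theorem \ref{sard} on $x_*+\cM$ gives $|f|\lesssim\sigma^{1/2}$ on $\gamma$. By Euler's identity,
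\[
\nabla f(x)\cdot x_*=f(x)-\nabla f(x)\cdot(x-x_*)=O(\sigma^{1/2})\qquad(x\in\gamma).
\]
With \eqref{transv}, this bounds the restriction of $\nabla f(x)$ to $\cM+\R\hat x$ by $CK^\tau\sigma^{1/2}$. Put $E=(\cM+\R\hat x)\cap\ker L$. This space is nonzero and orthogonal to $\nabla h(\hat x)$, and
\begin{equation}\label{flat}
\big|\nabla h(x)|_E\big|\lesssim K^\tau\sigma^{1/2}\qquad(x\in\gamma).
\end{equation}

\smallskip\noindent{\bf Step 3: steepness.} Project $\gamma$ radially by $x\mapsto L(\hat x)x/L(x)$. The image is a curve in $\hat x+E$ which starts at $\hat x$. By homogeneity \eqref{flat} holds along it. Since $x^*-x_*\in\cM$, \eqref{transv} gives
\[
\dist(x^*,\R\hat x)=\dist(x^*-x_*,\R\hat x)\ge\tfrac12K^{-\tau}\rho_{i+1}.
\]
So the curve meets every sphere centred at $\hat x$ of radius at most $\xi$, for some $\xi\sim K^{-\tau}\rho_{i+1}$. Then \eqref{steep} and \eqref{flat} give
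\[
(K^{-\tau}\rho_{i+1})^\alpha\lesssim K^\tau(K^c\rho_i)^{1/2}=K^{-1}(K^{-\tau}\rho_{i+1})^\alpha ,
\]
which is false for large $K$. \qed

\section{Landau levels. Proof of Lemma \ref{ladder}}\label{appB}

\noindent{\bf Case (I).} Here $b=1$ and $H'\ge7/8$. Take $f_k=e^{\im(k+1)x}$ and $\vartheta_k=\lfloor(k+1)^\beta\rfloor$. The projector $\Pi_*$ commutes with the $\Gamma_l$. Since $\vartheta_{k+1}-\vartheta_k\in\{0,1\}$, we get $c_k=1$ for all $k$. The entries of $\Pi_*\Gamma_l-J_l$ have divisors of modulus at least $3/4$, so (b) follows from Lemma \ref{divi}.

\medskip\noindent{\bf Case (II).} Here $b=4\pi$. The map
\[
\phi\mapsto\sum_{a\in\Z}\phi(x+a)e^{2\pi\im(z+ay)}
\]
is an isometry from $L^2(\R)$ into $L^2(M_3)$. It intertwines $-\partial_x^2+4\pi^2x^2+4\pi^2$ with $-\Delta$, and it commutes with multiplication by periodic functions of $x$. Let $f_k$ be the images of the Hermite eigenfunctions, and complete them to an eigenbasis. Let $\vartheta_k$ be their Laplace eigenvalues, which have spacing $b$. Separating the central characters shows that every nonzero eigenvalue of $-\Delta$ is at least $4\pi^2$. The bound on $H'$, (a) and (b) follow as in case (I).

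\medskip\noindent{\bf Case (III).} Let $p\in\mathcal O$ with $p,p'>0$. The map
\[
\phi\mapsto\sum_{a\in\mathcal O}\phi(x+a,x'+a')\,e^{2\pi\im[p(z+ay)+p'(z'+a'y')]}
\]
is a multiple of an isometry from $L^2(\R^2)$ into $L^2(M_6)$. It is well defined because $a+a'\in\Z$ for all $a\in\mathcal O$, and it commutes with multiplication by $g_1$ and $\bar g_1$. Products of Hermite functions give normalized eigenfunctions $f_{p,k,i}$, $k,i\ge0$, with eigenvalues
\[
4\pi p(k+\tfrac12)+4\pi p'(i+\tfrac12)+4\pi^2(p^2+p'^2).
\]
Different $p$ give different central characters, so all these functions are orthogonal. We complete them to an eigenbasis, which does not depend on $V$. The lattice $\{(a,a')\}$ has an orthogonal basis with lengths $\sqrt2$ and $2$. Separating the central characters shows that every nonzero eigenvalue of $-\Delta$ is at least $\pi^2$.

Let $\upsilon\to0$ run through the powers of $3-2\sqrt2$, so that $\upsilon'=1/\upsilon$. Let $p$ be the least integer multiple of $\upsilon$ with $2\pi p\ge\omega_0+\upsilon$, and define $\e$ by
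\[
\e^2=2\pi p-\omega_0\sim\upsilon .
\]
Then $b=4\pi p<13$, $p\sim1$ and $p'=p\upsilon^{-2}\sim\e^{-4}$. Take $f_k=f_{p,k,0}$, and let $\vartheta_k$ be its Laplace eigenvalue minus $V_0$. The bound on $H'$ and (a) follow.

To prove (b), let $\Pi^{(i)}$ be the projector on the span of the $f_{p,k,i}$, $k\ge0$. Then $\Pi_*\Gamma_l=\sum_i\Pi_*\Gamma_l\Pi^{(i)}$. The term $i=0$ is treated as in case (I). Multiplication by $e^{2\pi\im jx'}$, $|j|\le2$, sends the ground state in $x'$ to a coherent state with parameter $O(p'^{-1/2})=O(\e^2)$. So the sum over $i>200$ has norm $O(\e^{400})$, which is $O(\delta)$.

For $1\le i\le200$ the divisors are $4\pi p(j-i\upsilon^{-2})+O(\e^{320})$ with $j\in\Z$. The number $j-i\upsilon^{-2}$ is a nonzero element of $\mathcal O$. If its modulus is less than one, its conjugate is $O(\upsilon^{-2})$. The product of the two is a nonzero integer, so $|j-i\upsilon^{-2}|\gtrsim\upsilon^2\sim\e^4$. Lemma \ref{divi} now gives (b).

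\medskip\noindent{\bf Proof of (c) in cases (II) and (III).} We have $J_0=0$ and $c_k=\frac12\langle g_1f_k,f_{k+1}\rangle$. In terms of the annihilation operator $\mathsf a$, one has $2\pi x=\alpha(\mathsf a+\mathsf a^*)$ with $\alpha=2\pi/\sqrt b\sim1$. The entry $(k+1,k)$ of $\sin(\alpha(\mathsf a+\mathsf a^*))$ is $\alpha e^{-\alpha^2/2}L_k^1(\alpha^2)/\sqrt{k+1}$, where $L^\kappa_k$ are the Laguerre polynomials. The same entry of the cosine is zero. In case (III) these entries are multiplied by the ground state means of $\cos2\pi x'$ and $\cos4\pi x'$, which tend to one. Hence
\[
\sqrt{k+1}\,c_k=A_1L_k^1(\alpha^2)+\im A_2L_k^1(4\alpha^2),\qquad A_1,A_2>0,\quad A_1\sim A_2\sim1 .
\]
Fej\'er's formula \cite[Theorem 8.22.1]{Sze} states that, for real $\kappa$ and locally uniformly in $t>0$,
\[
L_k^\kappa(t)=\pi^{-1/2}e^{t/2}t^{-\kappa/2-1/4}k^{\kappa/2-1/4}\Big(\cos\big(2\sqrt{kt}-\tfrac{\kappa\pi}2-\tfrac\pi4\big)+O(k^{-1/2})\Big).
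\]
The functions $\cos(\varphi-3\pi/4)$ and $\cos(2\varphi-3\pi/4)$ have no common zero. So $|c_k|\sim k^{-1/4}$ for large $k$.

Let $\partial$ be the forward difference in $k$. We have $\partial L_k^\kappa=L_{k+1}^{\kappa-1}$, so Fej\'er's formula gives $\partial^i(\sqrt{k+1}\,c_k)=O(k^{1/4-i/2})$ for $i\le3$. Hence $l_k=\log|c_k|$ satisfies $\partial^il_k=O(k^{-i/2})$ for $i=1,2,3$. Now sum the identity
\[
\partial l_k=\tfrac12(l_{k+2}-l_k)-\tfrac14(\partial l_{k+2}-\partial l_k)+\tfrac14\partial^3l_k
\]
over $k,k+2,\dots,k+2p$. The first two terms telescope and the third is summable. So the logarithm of the product in (c) is $\frac12(l_{k+2p+2}-l_k)+O(1)$, which is bounded above. \qed

\end{document}
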